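\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tcolorbox,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ot}{\widetilde O}
\newcommand{\E}{\mathbf E}
\newcommand{\G}{\mathcal G}
\newcommand{\tA}{\widetilde A}
\newcommand{\tB}{\widetilde B}
\newtcolorbox{graybox}{colback=black!8,boxrule=0pt,arc=0pt}
\newtcolorbox{algbox}{colback=white,colframe=black,boxrule=1pt,arc=0pt}

\title{Streaming Edge Coloring with a Near-Optimal\\ Number of Extra Colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A simple graph of maximum degree $\Delta$ always has a proper edge coloring with $\Delta+1$ colors. We ask how close to this bound an algorithm can get if it reads the edges once, in an arbitrary order, and writes their colors to an output stream.

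Behnezhad and Saneian obtained $O(\Delta^{1.5}/s+\Delta)$ colors in $\Ot(ns)$ space on $n$-vertex graphs.\footnote{$\Ot(\cdot)$ hides factors polylogarithmic in $n$.} Their bound reaches $O(\Delta)$ at $s=\sqrt\Delta$ and does not improve with more space.

We determine the trade-off from that point on. For every $1\le q\le\sqrt\Delta$, we give a randomized polynomial-time algorithm that uses $\Delta+q$ colors and $\Ot(n\Delta/q)$ space. In particular, $\Ot(n\sqrt\Delta)$ space suffices for $\Delta+\sqrt\Delta$ colors. Throughout this range, the number of extra colors is optimal for the space used, up to polylogarithmic factors.
\end{abstract}

\section{Introduction}

A graph streaming algorithm sees the edges of a graph one at a time and has room for only a small fraction of them. In the \emph{edge coloring} problem, it must color every edge so that edges with a common endpoint get different colors. The answer does not fit in memory either, so it is written to an output stream that cannot be read back. The algorithm therefore needs a compact way of knowing which colors are still free at each vertex.

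Without a space limit, Vizing's theorem gives $\Delta+1$ colors, and $\Delta$ are clearly necessary. Streaming algorithms have kept their records compact by abandoning at least a constant fraction of the palette at each vertex. To get near Vizing's bound, a vertex of degree $\Delta$ must use almost all of it.

\paragraph{Prior works:} The first algorithms used $O(\Delta^2/s+\Delta)$ colors in $\Ot(ns)$ space \cite{BDHKS,CL,ASZ}. Behnezhad and Saneian \cite{BS} improved this to $O(\Delta^{1.5}/s+\Delta)$, which gives $O(\Delta)$ colors in $\Ot(n\sqrt\Delta)$ space. Ghosh and Stoeckl \cite{GS} proved the latter bound independently. In near-linear space, Chechik, Mukhtar and Zhang \cite{CMZ} obtained $\Ot(\Delta^{1.5})$ colors, and Chechik, Chen and Zhang \cite{CCZ} lowered this to $\Ot(\Delta^{4/3+\varepsilon})$. All of these adversarial-order bounds exceed Vizing's by at least a constant factor. This raises the following question:
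\begin{quote}\em
How many colors beyond $\Delta$ are needed in $\Ot(n\sqrt\Delta)$ space, and how fast does this number fall as the space grows?
\end{quote}

\paragraph{Our contribution:} We answer both parts up to polylogarithmic factors.

\begin{graybox}
\begin{theorem}\label{thm:main}
For every integer $1\le q\le\sqrt\Delta$, a randomized polynomial-time streaming algorithm computes, with high probability, a $(\Delta+q)$ edge-coloring under arbitrary edge arrivals in $\Ot(n\Delta/q)$ space.
\end{theorem}
\end{graybox}

In the notation of \cite{BS}, space $\Ot(ns)$ with $\sqrt\Delta\le s\le\Delta$ now gives $\Delta+\Delta/s$ colors in place of $O(\Delta)$. The smallest such $s$ yields:

\begin{graybox}
\begin{corollary}
Under arbitrary edge arrivals, $\Ot(n\sqrt\Delta)$ space suffices for $\Delta+\sqrt\Delta$ colors.
\end{corollary}
\end{graybox}

Our contribution is the algorithm. To calibrate it, Appendix~\ref{app:lb} gives an elementary argument that $\Omega(n\Delta/q)$ bits are necessary for $q$ up to a constant times $\sqrt\Delta$.

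We do not obtain the bound $\Ot(n\Delta/q)$ for $q\gg\sqrt\Delta$ under arbitrary arrivals, and we make no claim about the trade-off of \cite{BS} for $s\ll\sqrt\Delta$. Under random arrivals, Theorem~\ref{thm:main} does extend to all $q$.

\begin{graybox}
\begin{theorem}\label{thm:random}
If the edges arrive in uniformly random order, the guarantee of Theorem~\ref{thm:main} holds for every $1\le q\le\Delta$.
\end{theorem}
\end{graybox}

\subsection{Further Related Work}

Charikar and Liu \cite{CL} obtained $(1+o(1))\Delta$ colors in near-linear space under random arrivals. Chang, Mishra, Nguyen and Salim \cite{CMNS} proved an $\Omega(n)$ space lower bound for $2\Delta-1$ colors. Chang, Dolatabadi and Nguyen \cite{CDN} recently studied $(1+\varepsilon)\Delta$ colors in the two-party communication model.

We borrow two ideas from online edge coloring, where memory is unlimited. The reduction to rounds of matchings follows Cohen, Peng and Wajc \cite{CPW}. Our random matching process, and its analysis through Freedman's inequality, are adapted from Blikstad, Svensson, Vintan and Wajc \cite{BSVW}. We also use expander decomposition \cite{KVV}, exponential costs for online load balancing \cite{AAFPW}, sampling by effective resistance \cite{SS}, and fingerprints in the style of Kleitman and Winston \cite{KW}. Running an algorithm on a substitute graph recovered from a sketch is similar in spirit to the de-sparsification of Assadi, Khanna and Putterman \cite{AKP}.

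\subsection{Preliminaries}

As in \cite{BS}, the graph is simple, the stream does not depend on the algorithm's coins, and space is counted in words of $O(\log n)$ bits. The algorithm knows $n$ and an upper bound $\Delta\le n-1$ on the degrees.

Put $N=2n$ and
\[
\ell=\lceil c_0\log N\rceil,\qquad \delta=\ell^{-4},\qquad \Lambda=\ell^{9},
\]
where $c_0$ is a large constant. Outside of space and time bounds, the constants in $O(\cdot)$ and $\Omega(\cdot)$ do not depend on $c_0$. Thus $\ell$, and even $\ell/\log N$, exceeds all of them. We write \emph{w.h.p.}\ for probability $1-e^{-\Omega(\ell)}$, which survives a union bound over $N^{O(1)}$ events.

A graph has \emph{conductance} at least $\phi$ if every cut has at least $\phi$ times as many edges as the smaller of the degree sums of its two sides. Besides the Chernoff bound, we use three tail bounds.

\begin{proposition}[Freedman \cite{Fr}]
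Let $Q_t$ be a martingale whose increments are at most $b$ in absolute value, and let $V_t$ be the sum of the conditional variances of its first $t$ increments. Then
$\Pr[\exists t: |Q_t-Q_0|\ge y,\ V_t\le v]\le2\exp(-y^2/(2v+2by/3))$.
\end{proposition}

\begin{proposition}[matrix Chernoff \cite{Tr}]\label{prop:matrix}
Let $X_i$ be independent positive semidefinite $d\times d$ matrices with $\E\sum X_i=M\succ0$ and $X_i\preceq\rho M$. Then $\sum X_i\succeq M/2$ with probability at least $1-de^{-1/(8\rho)}$.
\end{proposition}

\begin{proposition}\label{prop:limited}
A sum of $\ell$-wise independent variables in $[0,b]$ with mean at most $\mu$ exceeds $2(\mu+\ell b)$ with probability at most $2^{-\ell}$.
\end{proposition}
\noindent The last bound holds because the $\ell$-th moment of the sum is at most $(\mu+\ell b)^\ell$.

\section{Overview of Techniques}

The algorithm is a chain of polylogarithmically many stages. Each stage spends a small part of the palette and passes its uncolored edges to the next. Its task is to make each of its colors a matching that misses any given vertex with probability only about $q/\Delta$.

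\paragraph{Recomputing instead of remembering:} We repeatedly remove from a buffer a bipartite expander of minimum degree about $s\approx\Delta/q$, called a \emph{piece}. A vertex lies in at most $\Delta/s\le s$ pieces, so we can keep a few words for every vertex of every piece. These words describe a weighted \emph{virtual} graph with the same degrees as the piece. For each color we run an online matching process on the virtual graphs. The process can be replayed at any time, so we always know exactly where the color is free. The virtual graphs are chosen by load balancing, because the process loses its concentration if some pairs of vertices accumulate large weight.

\paragraph{From virtual edges to real edges:} The vertices matched virtually in a piece form a random-like set with exactly as many vertices on each side. We show that the real piece has a perfect matching on this set. Hence no color is lost while the stream is being read.

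\paragraph{Finishing each color:} We also keep a random reserve of edges, sampled at a higher rate near vertices whose edges are almost exhausted. At the end, the reserve must match almost all vertices at which a color is still free. A violation of Tutte's condition would give a large imbalance of free vertices across some cut. But the imbalance is created only by virtual edges crossing that cut, so its variance is proportional to the size of the cut, as is the capacity of the reserve. Two rounds of fingerprints reduce the number of relevant cuts enough for a union bound.

\section{Edge-Arrivals: $(\Delta+q)$ Edge-Coloring with $\Ot(n\Delta/q)$ Space}

\subsection{Basic Reductions}

The following lemma describes one stage.

\begin{lemma}\label{lem:stage}
Let $D\le n-1$ and $s$ be integers with $\ell^8\sqrt D\le s\le D/4$, and let $C=\lfloor D/\ell^{10}\rfloor$. There is a polynomial-time algorithm with space $\Ot(ns)$ that reads a graph of maximum degree at most $D$, properly colors some of its edges with $C$ colors, and passes on the others as a stream. W.h.p.\ it does not abort, and the edges passed on have maximum degree at most $D-C+2(D/s+\ell)$.
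\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $q<\ell^{13}$, store the graph and apply Vizing's theorem. Otherwise let $s=\lceil\ell^{12}\Delta/q\rceil$ and $D_0=\Delta$. While $D_i\ge4s$, stage $i$ applies Lemma~\ref{lem:stage} with $D=D_i$ and $C_i$ new colors to the edges passed on by the previous stage. We then set $D_{i+1}=D_i-C_i+\lceil2(D_i/s+\ell)\rceil$. The stages run concurrently with independent coins, so the input of each stage is independent of its own coins.

Since $D_{i+1}\le(1-\Omega(\ell^{-10}))D_i$, there are $O(\ell^{11})$ stages. The edges that remain have degree below $4s$. We store them and apply Vizing's theorem with new colors. The space is $\Ot(ns)$, and the number of colors is $\Delta+1+O(\ell^{11}(\Delta/s+\ell))=\Delta+O(q/\ell)\le\Delta+q$.
\end{proof}

\begin{claim}
In Lemma~\ref{lem:stage}, we may assume that the input $G=(V,E)$ is $D$-regular on $N$ vertices.
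\end{claim}
\begin{proof}
When the stream ends, append dummy edges that join each $v$ to $D-\deg(v)$ of $n$ new vertices, visiting the new vertices cyclically. The degrees still missing at the new vertices lie in $[0,n-1]$, differ by at most one, and have an even sum. Such a sequence is graphic, and the Havel--Hakimi procedure generates a realization in $O(n)$ space. Dummy edges are omitted from both outputs.
\end{proof}

From now on let
\[
p=s/D,\qquad \beta=D/s^2=1/(Dp^2)\le\ell^{-16}.
\]

\subsection{The Algorithm}

\paragraph{Pieces:} Arriving edges enter a buffer. Every vertex has a \emph{budget} $x_v$, initially $1$.

\begin{definition}[piece]
A \emph{piece} of type $\xi\in\{2p,4p,8p,\dots\}$ is a bipartite subgraph $X$ of the buffer, with sides $L_X$ and $R_X$, such that
\begin{itemize}
\item $X$ has conductance at least $\ell^{-3}$;
\item $2s\le\deg_X(v)\le Dx_v/2$ for each vertex $v$ of $X$;
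\item $\xi\le\min(x_u,x_v)<2\xi$ for each edge $uv$ of $X$.
\end{itemize}
Its \emph{rate} is $p_X=p/\xi\in[p,1/2]$. When $X$ is removed from the buffer, each $x_v$ decreases by $(1-p_X)\deg_X(v)/D$.
\end{definition}

A piece at most halves a budget, so budgets never fall below $p$. At all times, at most $Dx_v$ edges of $v$ lie outside the removed pieces.

\begin{claim}\label{cl:piece}
If the buffer has a subgraph of minimum degree at least $\ell^2s$, then a piece can be found deterministically in polynomial time and space linear in the size of the buffer.
\end{claim}
\begin{proof}
Let $U$ be the vertex set of the subgraph. Ignore the at most $2s|U|$ edges at vertices with $x_v<2p$. Keep the edges of the most frequent type, and then a bipartite subgraph with at least half of them. Split this subgraph into four, each with degrees at most $\lceil\deg(v)/4\rceil\le Dx_v/2$, by splitting the vertices into copies of degree at most four and applying K\H onig's theorem. The largest of the four has at least $\ell s|U|$ edges.

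Now repeatedly delete a vertex of degree below $2s$, or the edges of a cut of conductance at most $1/\ell$ in some component. Cheeger's sweep, with power iteration, finds such a cut unless the component has conductance at least $\ell^{-3}$. Vertex deletions remove at most $2s|U|$ edges. Charge each cut to the edge-ends on its smaller side, at most $1/\ell$ to each. An edge-end is charged $O(\log N)$ times, so the cuts remove at most half of the edges. Some component therefore survives, and it is a piece.
\end{proof}

\paragraph{Virtual graphs:} Each piece is replaced by a weighted graph with a short description.

\begin{lemma}\label{lem:virtual}
When $X$ is removed, we can deterministically choose $\omega^X\in[0,2]^{L_X\times R_X}$ in which each vertex $v$ has weighted degree $\deg_X(v)$, so that $\Omega_{uv}:=\sum_X\omega^X_{uv}\le\ell$ for every unordered pair $uv$. We store $O(1)$ words per vertex of $X$. Choosing the weights, and evaluating any of them later, takes polynomial time and $\Ot(n)$ working space.
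\end{lemma}
\begin{proof}
Let $\Omega$ be the sum over the earlier pieces, and let $\Psi=\sum_{uv}2^{\Omega_{uv}/10}$. We maintain $\Psi\le2N^2$, which implies $\Omega_{uv}\le\ell$. Put $\lambda_{uv}=2^{\lfloor\Omega_{uv}/10\rfloor}$ and $\lambda(X)=\sum_{uv\in E(X)}\lambda_{uv}$. For $a\in\mathbb R^{V(X)}$ define
\[
\Phi(a)=\min_{\omega\in[0,1]^{L_X\times R_X}}\ \sum_{uv}\Big(\lambda_{uv}\omega_{uv}+\frac{\omega_{uv}^2}2\Big)+\sum_va_v\Big(\deg_X(v)-\sum_u\omega_{uv}\Big).
\]
The minimizer $\omega_{uv}$ is $a_u+a_v-\lambda_{uv}$ clipped to $[0,1]$. The function $\Phi$ is concave. Its gradient is the vector $r$ of degree errors, and is $2N$-Lipschitz. Also $\Phi(0)=0$, and taking $\omega=X$ shows that $\Phi\le\frac32\lambda(X)$.

At the maximizer of $\Phi(a)-\eta\|a\|^2/2$ we thus have $r=\eta a$ and $\eta\|a\|^2\le3\lambda(X)$. Hence
\[
\|r\|^2\le3\eta\lambda(X),\qquad \sum\lambda_{uv}\omega_{uv}\le\Phi(a)-\eta\|a\|^2\le\tfrac32\lambda(X).
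\]
Take $\eta=N^{-50}$. Gradient ascent finds this maximizer to any inverse-polynomial accuracy in polynomial time. We obtain an $a$ with $O(\log N)$-bit entries for which all degree errors are below $N^{-20}$. Multiply $\omega$ by $1-N^{-20}$. The degree deficits $r'_v$ are now in $[0,N^{-18}]$ and have the same sum $\sigma>0$ on both sides. Adding $r'_ur'_v/\sigma$ to each entry makes the degrees exact.

The result $\omega^X$ satisfies $\sum\lambda_{uv}\omega^X_{uv}\le2\lambda(X)$. So $\Psi$ grows by at most $\sum2\lambda_{uv}\omega^X_{uv}/10\le\frac25\lambda(X)$. The pieces are edge-disjoint subgraphs of a simple graph, so their values $\lambda(X)$ sum to at most the new $\Psi$. Therefore $\Psi\le N^2+\frac25\Psi$, as required.

We store $a$, $r'$, $\sigma$ and the two sides. To evaluate a pair, scan the pieces in order while maintaining $\Omega_{uv}$.
\end{proof}

\paragraph{The matching process:} A \emph{step} is a triple $e=(X,u,v)$ with $u\in L_X$ and $v\in R_X$. It has weight $w_e=(1-p_X)\omega^X_{uv}/D$, rate $p_e=p_X$, and the type of $X$. Steps are numbered in order of $X$, then $u$, then $v$. For each color, start with $Y_v=1$ for all $v$. At step $e=(X,u,v)$, let
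\[
P_e=\min\{1/2,\ w_eY_uY_v\},
\]
draw $M_e\in\{0,1\}$ with mean $P_e$, and multiply both $Y_u$ and $Y_v$ by $(1-M_e)/(1-P_e)$. If $M_e=1$, we say that $u$ and $v$ are \emph{matched}. A vertex is matched at most once.

For color $c$, let $S_{X,c}$ be the set of vertices matched in the steps of $X$. It has equally many vertices in $L_X$ and $R_X$. Let $S_c$ be the set of vertices that are never matched.

\begin{definition}[hosts]
The \emph{host of a piece} $X$ has vertex set $V(X)$ and gives weight $h_{uv}=(1-p_X)/D$ to each edge of $X$. The \emph{final host} has vertex set $V$. It gives weight $p_X/D$ to the edges of each piece $X$, and $1/D$ to the edges left in the buffer at the end. All other pairs have weight zero. In any host, let
\[
\pi_v=\sum_uh_{uv},\qquad k_{uv}=\frac{h_{uv}}{\pi_u\pi_v},\qquad \kappa_v=\frac1{s\pi_v}.
\]
\end{definition}

By regularity, $\pi_v$ in the final host equals the final budget $x_v^*$. Hence in every host
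\begin{equation}\label{eq:host}
p\le\pi_v\le1,\qquad k_{uv}\le\frac1{D\pi_u\pi_v}\le\kappa_u\le\beta .
\end{equation}
Pieces, steps and hosts depend only on the input stream.

\begin{algbox}
\textbf{Algorithm 1:} One stage, with colors $1,\dots,C$.
\begin{enumerate}
\item Add each arriving edge to the buffer. While the buffer has a subgraph of minimum degree at least $\ell^2s$:
\begin{enumerate}
\item Remove a piece $X$, update the budgets, and store $p_X$ and the description of $\omega^X$.
\item Independently for each edge $uv$ of $X$, choose at most one of the following outcomes. With probability $p_X$, put it in the \emph{reserve}. For each $c$ with $u,v\in S_{X,c}$, \emph{offer} it to $c$ with probability $\Lambda k_{uv}$, computed in the host of $X$.
\item For each $c$, give color $c$ to a perfect matching of $S_{X,c}$ among the edges offered to $c$. Pass on the edges of $X$ that are neither colored nor reserved.
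\end{enumerate}
\item At the end, move the buffer to the reserve and use the final host.
\begin{enumerate}
\item Independently offer each reserved edge $uv$ to at most one color, choosing each $c$ with $u,v\in S_c$ with probability $\Lambda/(D\pi_u\pi_v)$.
\item For each $c$, put each $v\in S_c$ in a set $W_c$ independently with probability $\Lambda\kappa_v$. Give color $c$ to a matching that covers $S_c\setminus W_c$, among the edges offered to $c$.
\item Pass on the remaining edges.
\end{enumerate}
\end{enumerate}
Abort if the probabilities for an edge sum to more than one, a required matching does not exist, or the reserve exceeds $\ell^3sN$ edges.
\end{algbox}

\subsection{Space Complexity}

\begin{claim}\label{cl:own}
Each edge of $G$ can be assigned to one of its endpoints so that every vertex receives total weight $O(\ell^2p)$ in the final host.
\end{claim}
\begin{proof}
The final buffer is $\ell^2s$-degenerate, which takes care of its edges. Assign an edge of a piece $X$ to an endpoint $v$ whose budget was below $2\xi$, so that $p_X\le2p/x_v$. The weight that $v$ receives from $X$ is then at most $4p$ times the relative decrease of $x_v$. The total is at most $4p\ln(1/p)$.
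\end{proof}

The expected size of the reserve is $D$ times the total weight of the final host. So the reserve has $O(\ell^2sN)$ edges w.h.p., and the buffer always does. A vertex lies in at most $D/(2s)\le s$ pieces, so the virtual graphs take $O(ns)$ words.

It remains to store the coins of the matching processes. The steps $(X,u,\cdot)$ are consecutive, and at most one of them succeeds. Their probabilities up to the first success can be computed before any of them is run. One uniform number in $[0,1]$ therefore decides them all. For each $X$ and $u\in L_X$, we store an independently chosen $\ell$-wise independent hash function from colors to such numbers. This takes $\Ot(ns)$ words, and it makes the processes of any $\ell$ colors independent.

A process can now be replayed from the start in $\Ot(n)$ space, and we handle one color at a time. To make its choice, an edge keeps one fresh uniform number and a running sum of probabilities. All operations take polynomial time.

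We describe the process with exact arithmetic. It has $N^{O(1)}$ steps, and the analysis keeps every nonzero $Y_v$ in $[1,N]$. Rounding to a large enough $O(\log N)$ bits therefore changes the identities of Section~\ref{sec:process} by at most $N^{-100}$, which the estimates there absorb. The trackers used there remain exact martingales when defined with the probabilities actually used.

\subsection{Correctness and the Number of Colors}

Fix a color $c$. For a given host, let $S$ be the corresponding set $S_{X,c}$ or $S_c$. For a vector $a$, write $a(S)=\sum_{v\in S}a_v$ and $\pi(a)=\sum_v\pi_va_v$. Given $S$, let $\Gamma$ be the random graph on $S$ that contains each pair independently with probability $\Lambda k_{uv}$. Let $W\subseteq S$ contain each vertex independently with probability $\Lambda\kappa_v$. The next two sections prove the following lemmas.

\begin{lemma}\label{lem:typical}
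There is an event $\G$, determined by the process of color $c$ and holding w.h.p., with these properties in every host.
\begin{enumerate}
\item[(a)] Fix a vector $a$ with entries in $[0,1]$ and $z\ge\ell$. Except with probability $O(e^{-z})$, the event $\G$ implies $|a(S)-\pi(a)|=O(\delta\pi(a)+\ell^6z)$.
\item[(b)] For $u\ne v$, $\Pr[\G,\ u,v\in S]=O(\pi_u\pi_v)$. In the final host, also $\Pr[\G,\ v\in S]=O(\pi_v)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:piecematch}
In the host of a piece, $\Gamma$ has a perfect matching w.h.p.
\end{lemma}

\begin{lemma}\label{lem:final}
In the final host, $\Gamma$ has a matching that covers $S\setminus W$ w.h.p.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:stage}]
Consider the offer probabilities of one edge in Step 1(b) or 2(a), counting a color only if its event $\G$ holds. They are $\ell$-wise independent and at most $\Lambda\beta$ each. By Lemma~\ref{lem:typical}(b), their sum has mean $O(C\Lambda/D)=O(1/\ell)$. By Proposition~\ref{prop:limited}, w.h.p.\ all events $\G$ hold and all these sums are at most $1/2$.

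Given any hash functions for which this happens, the edges offered to a color are distributed as $\Gamma$. For the final host, this is because $uv$ is reserved with probability $Dh_{uv}$. By Lemmas~\ref{lem:piecematch} and~\ref{lem:final}, w.h.p.\ the algorithm does not abort.

Each edge is offered at most once. For a fixed $c$, the sets $S_{X,c}$ and $S_c$ are pairwise disjoint, so the coloring is proper. A vertex $v$ misses color $c$ only if $v\in W_c$. Jointly with $\G$, this has probability $O(\pi_v\Lambda\kappa_v)=O(\Lambda/s)$. By Proposition~\ref{prop:limited}, w.h.p.\ every vertex misses at most $2(D/s+\ell)$ of the $C$ colors.
\end{proof}

\section{Analysis of the Matching Process}\label{sec:process}

In this section we prove Lemma~\ref{lem:typical}. Let $Y_v(t)$ be the value after step $t$, and let $x_v(t)=1-\sum_{e\le t,\,e\ni v}w_e$. Between pieces, $x_v(t)$ is the budget of $v$. We use two facts:
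\begin{itemize}
\item up to and including a step of type $\xi$, both its endpoints have $x_v(t)\ge\xi/2$;
\item the steps on any one pair have total weight at most $\ell/D$.
\end{itemize}

Call time $t$ \emph{good} if, for every vertex $v$ and interval $J$ of steps,
\begin{equation}\label{eq:good}
\Big|\sum_{e\in J,\,e\ni v}w_e\big(Y_{u}(\min\{t,e-1\})-1\big)\Big|\le\delta\Big(p+\sum_{e\in J,\,e\ni v}p_ew_e\Big),
\end{equation}
where $u$ is the other endpoint of $e$. The right side is at most $2\delta x^*_v$. Let $\G$ be the event that all times are good. For the analysis, stop the process at the first time that is not good.

In the stopped process, every unmatched vertex satisfies
\begin{equation}\label{eq:Y}
1/Y_v(t)=1-\sum_{e\le t,\,e\ni v}w_eY_u(e-1)=(1\pm2\delta)\,x_v(t).
\end{equation}
Indeed, by induction $w_eY_uY_v=O(\ell\beta)<1/2$. So an unsuccessful step lowers $1/Y_v$ by $P_e/Y_v=w_eY_u$. Now apply \eqref{eq:good} at time $t-1$ with $J=[1,t]$.

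\begin{definition}[tracker]
A \emph{tracker} $Z$ is specified by one or two vertices and a deadline. It starts at $1$. Each step $e$ up to the deadline that touches at least one of these vertices \emph{affects} $Z$, multiplying it by $(1-M_e)/(1-P_e)$.
\end{definition}

Trackers are martingales. Until its deadline, the tracker of $v$ equals $Y_v$. The tracker of $\{u,v\}$ equals $Y_uY_v\prod(1-P_{e'})$, where the product is over the past steps on the pair $uv$.

\begin{lemma}\label{lem:tracker}
Let $Q=\sum_j\alpha_jZ_j$ be a fixed nonnegative combination of trackers. Suppose that before every step of the stopped process, the terms it affects sum to at most $b$. For $0<\theta\le1$ and $z\ge\ell$, with probability at least $1-e^{-z}$ we have, for all $t$,
\[
|Q(t)-Q(0)|\le y:=\theta Q(0)+b\ell^2z/\theta .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:Y}, trackers stay below $N^3$. Hence the sum of $P_e$ over the steps that affect $Z_j$ while it is nonzero is $O(\log N)$. For $0\le i\le\lceil3\log_2N\rceil$, let $Z_j^i$ be $Z_j$ frozen once it is at least $2^i$, and let $Q^i=\sum_j\alpha_jZ^i_j$. The last $Q^i$ equals $Q$. The running maximum of $Z_j$ is at most $2\sum_iZ_j^i$.

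Each $Q^i$ is a martingale with increments at most $b$. Its conditional variance at step $e$ is at most $2bP_e\sum\alpha_jZ_j(e-1)$, summed over the affected $j$. Its total conditional variance through step $t$ is therefore $O(b\log N)\sum_{i'}Q^{i'}(t-1)$.

Stop when some $Q^i$ first deviates from $Q(0)$ by more than $y$. Through that step, the variance is $O(b\log^2N)(Q(0)+y)=O(by\log^2N/\theta)$. Freedman's inequality and a union bound over $i$ finish the proof.
\end{proof}

\begin{claim}
The event $\G$ holds w.h.p.
\end{claim}
\begin{proof}
Fix $v$, $J$ and a type $\xi$, and consider the terms of that type in \eqref{eq:good}. They form a combination of one-vertex trackers with $b=O(\ell/(D\xi))$. Apply Lemma~\ref{lem:tracker} with $\theta=\delta p/\xi$ and $z=\ell$. The deviation is at most $\delta\sum p_ew_e+O(\ell^8\beta p)$. Over the $O(\log N)$ types, the last terms sum to less than $\delta p$. So w.h.p.\ \eqref{eq:good} never fails.
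\end{proof}

\begin{lemma}\label{lem:edges}
Fix $a_e\in[-2,2]$ for all steps, $0<\theta\le1$ and $z\ge\ell$. Except with probability $O(e^{-z})$, the event $\G$ implies
\[
\Big|\sum_ea_e(M_e-w_e)\Big|=O\Big(\sum_e(\theta+\delta p_e)|a_e|w_e+\ell^2z/\theta\Big).
\]
\end{lemma}
\begin{proof}
By separating signs and scaling, assume that $a_e\in[0,1]$. For a step $e$ on $uv$ of type $\xi$, let $Z_e$ be the tracker of $\{u,v\}$ with deadline $e-1$. The earlier steps on $uv$ have $\sum P_{e'}=O(\ell/(D\xi^2))=O(\ell\beta p_e^2)$. On $\G$, the final value of $Z_e$ thus satisfies
\[
w_eZ_e\le P_e\le(1+\delta p_e)w_eZ_e .
\]
At a good time $t$, \eqref{eq:good} and \eqref{eq:Y} give
\[
\sum_{e>t,\,e\ni v}w_eZ_e(t)\le Y_v(t)\sum_{e>t,\,e\ni v}w_eY_u(t)=O(1).
\]
So Lemma~\ref{lem:tracker} applies with $b=O(1)$ to the coefficients $a_ew_e$, and also to $(1+\delta p_e)a_ew_e$. This proves the stated bound with $P_e$ in place of $M_e$.

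In particular, $\sum a_eP_e\le v_0$ for a fixed $v_0=O(\sum a_ew_e+\ell^2z/\theta)$. The martingale $\sum a_e(M_e-P_e)$ has total conditional variance at most $\sum a_eP_e$. Freedman's inequality bounds it by $O(\sqrt{v_0z}+z)=O(\theta v_0+z/\theta)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:typical}]
(a) For a piece $X$, apply Lemma~\ref{lem:edges} with $\theta=\delta$, taking $a_e=a_u+a_v$ on the steps of $X$ and zero elsewhere. For the final host, apply Lemma~\ref{lem:tracker} to $\sum_va_v\pi_vY_v$ with $b=O(1)$ and $\theta=\delta$. On $\G$, its final value is $(1\pm3\delta)a(S)$ by \eqref{eq:Y}.

(b) The tracker of $\{u,v\}$ is at least $Y_uY_v/2$. By \eqref{eq:Y} and Markov's inequality, the stopped process reaches time $t$ with $v$ unmatched with probability $O(x_v(t))$. It does so with both $u$ and $v$ unmatched with probability $O(x_u(t)x_v(t))$. This settles the final host.

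For a piece $X$, let $t$ be the time just before its steps, and condition on a history in which $u$ and $v$ are unmatched. Along every continuation of the stopped process, the steps of $X$ at $v$ have $\sum P_e=O(\pi_v/x_v(t))$. This follows from \eqref{eq:good}, \eqref{eq:Y} and $\pi_v\ge p$, since $X$ at most halves $x_v$. The same holds for $u$. So they are matched in two different steps of $X$ with probability $O(\pi_u\pi_v/(x_u(t)x_v(t)))$. They are matched to each other with probability $O(1/(Dx_u(t)x_v(t)))$, and $1/D\le p^2\le\pi_u\pi_v$.
\end{proof}

\section{From Virtual Matchings to Real Matchings}

\subsection{Comparing the Sample with Its Host}

Fix a host. For vertex sets $A$ and $B$, possibly overlapping, define the following sums over ordered pairs:
\[
h(A,B)=\sum_{u\in A,\,v\in B}h_{uv},\qquad k(A,B)=\sum_{u\in A\cap S,\,v\in B\cap S}k_{uv}.
\]
Define $\gamma(A,B)$ like $k(A,B)$, with weight $1/\Lambda$ on the edges of $\Gamma$ and zero elsewhere. For $g\in\{h,k,\gamma\}$ let
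\[
\partial_g(A,B)=g(A,B^c)+g(B,A^c).
\]
This is the weight of the cut defined by $(A\times\{0\})\cup(B\times\{1\})$ in the bipartite double cover.

Apply Lemma~\ref{lem:typical}(a) with $a_u=k_{uv}/\beta$, for which $\pi(a)=1/\beta$, and then the Chernoff bound. W.h.p.,
\begin{equation}\label{eq:deg}
\sum_{u\in S}k_{uv}=1\pm O(\delta)\ \text{ for all }v,\qquad \gamma(v,S)=1\pm O(\delta)\ \text{ for all }v\in S .
\end{equation}

For a vertex set $J$, define $\langle J\rangle=\{v:\sum_{u\in J}k_{uv}/(\ell\kappa_u)\ge1/2\}$. This definition does not involve $S$.

\begin{claim}[fingerprints]\label{cl:finger}
Assume the first part of \eqref{eq:deg}. For all $A,B\subseteq S$, there are $J_A\subseteq A$ and $J_B\subseteq B$ of total size $O(\ell(\kappa(A)+\kappa(B)))$ with
\[
|A\triangle(\langle J_B\rangle\cap S)|+|B\triangle(\langle J_A\rangle\cap S)|=O(\partial_k(A,B)).
\]
The same holds if $S=V$, $k$ is $1/D$ times the adjacency matrix of $G$, and $\kappa\equiv1/D$.
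\end{claim}
\begin{proof}
Let $F\subseteq S$ contain each $u$ independently with probability $\ell\kappa_u$. Take $J_A=A\cap F$ and $J_B=B\cap F$. Say that $u\in F$ sends $k_{uv}/(\ell\kappa_u)\le1/\ell$ to $v$. W.h.p.\ every $v$ receives at least $3/4$ in total.

In that case, a vertex of $A\setminus\langle J_B\rangle$ receives at least $1/4$ from outside $B$. A vertex of $(\langle J_B\rangle\cap S)\setminus A$ receives at least $1/2$ from $B$. The total amount sent from $S\setminus B$ to $A$ and from $B$ to $S\setminus A$ has mean $\partial_k(A,B)$. The other difference is symmetric. By Markov's inequality, some $F$ satisfies all the bounds.
\end{proof}

Below we use a constant number of fixed rules that build a vector $a$ with entries in $[0,1]$ from a constant number of vertex sets. Each rule gives $a=0$ when all the sets are empty. We call the total size $j$ of the sets the \emph{length}. There are $N^{O(j)}$ vectors of length $j$. So Lemma~\ref{lem:typical}(a) with $z=\ell j$ shows that w.h.p.\ all these vectors satisfy
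\begin{equation}\label{eq:short}
|a(S)-\pi(a)|=O(\delta\pi(a)+\ell^7j).
\end{equation}

\begin{lemma}\label{lem:model}
W.h.p.\ the following holds for all $A,B\subseteq S$. Put $\partial=\partial_\gamma(A,B)$ and $\tau=\kappa(A)+\kappa(B)$. Let $(\tA,\tB)=(\langle J_B\rangle,\langle J_A\rangle)$ be the pair of length $j=O(\ell\tau)$ from Claim~\ref{cl:finger}. Then:
\begin{enumerate}
\item[(i)] $\partial_k(A,B)\le2\partial+\tau$, so $(\tA,\tB)$ differs from $(A,B)$ on $O(\partial+\tau)$ vertices of $S$;
\item[(ii)] $\partial_h(\tA,\tB)=O(\partial+\ell^8\tau)$;
\item[(iii)] $\gamma(\tA,S)-\gamma(\tB,S)=\pi(\tA)-\pi(\tB)\pm O(\delta\partial+\ell^8\tau)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Condition on $S$. Let $L_k$ and $L_\gamma$ be the Laplacians of the double covers on $S\times\{0,1\}$. Let $K$ be the diagonal matrix of the $\kappa_v$, and let $M=L_k+K$. Take any vector $y$ and any copy $v'$ of a vertex $v$, and let $u'$ denote the copy of $u$ on the other side. Since $k_{uv}\le\kappa_u$,
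\[
y_{v'}^2\sum_{u\in S}k_{uv}\le2\sum_{u\in S}k_{uv}(y_{v'}-y_{u'})^2+2\sum_{u\in S}\kappa_uy_{u'}^2\le2y^{\mathsf T}My .
\]
So each edge of $\Gamma$ contributes at most $O(1/\Lambda)M$ to $L_\gamma$. Write $K$ as a sum of $\Lambda$ equal deterministic terms. Proposition~\ref{prop:matrix} gives $L_\gamma+K\succeq M/2$ w.h.p., that is, $L_k\preceq2L_\gamma+K$. Evaluating at indicator vectors proves (i). As a consequence,
\begin{equation}\label{eq:kappa}
\kappa(\tA\cap S)+\kappa(\tB\cap S)=O(\tau+\beta\partial).
\end{equation}

(ii) and (iii). We pass from $h$ to $k$ one endpoint at a time. Let
\[
a_v=\mathbf 1[v\in\tA]\sum_{u\notin\tB}\frac{h_{uv}}{\pi_v},\qquad a'_u=\mathbf 1[u\notin\tB]\sum_{v\in\tA\cap S}k_{uv}.
\]
Then $\pi(a)=h(\tA,\tB^c)$, $a(S)=\pi(a')$ and $a'(S)=k(\tA,\tB^c)$. The vector $a$ has length $j$, so \eqref{eq:short} applies to it.

The vector $a'$ depends on $S$, but it is nearly an average of short vectors. Sample a new $F$ as in Claim~\ref{cl:finger} and put
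\[
a^F_u=\mathbf 1[u\notin\tB]\min\Big\{2,\sum_{v\in\tA\cap F}\frac{k_{uv}}{\ell\kappa_v}\Big\}.
\]
Even given that a particular $v$ lies in $F$, the sum exceeds $2$ with probability $e^{-\Omega(\ell)}$. Hence $\E_Fa^F_u=(1\pm\delta)a'_u$. The vector $a^F/2$ has length at most $j+|\tA\cap F|$, whose mean is $O(\ell(\tau+\beta\partial))$ by \eqref{eq:kappa}. Averaging \eqref{eq:short} over $F$ and combining with the bound for $a$ gives
\[
k(\tA,\tB^c)=(1\pm O(\delta))\,h(\tA,\tB^c)\pm O(\ell^8\tau+\delta\partial).
\]
Given $S$, the Chernoff bound and a union bound show that w.h.p.\ $\gamma(\tA,\tB^c)=(1\pm\delta)k(\tA,\tB^c)\pm O(j)$ for all $j$ and all pairs of length $j$. So the last display also holds for $\gamma$, and likewise with $\tA$ and $\tB$ exchanged.

By (i) and \eqref{eq:deg}, $\partial_\gamma(\tA,\tB)=O(\partial+\tau)$. Adding the two estimates now gives (ii). Subtracting them and using (ii) gives (iii).
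\end{proof}

\subsection{Perfect Matchings in the Pieces}

\begin{proof}[Proof of Lemma~\ref{lem:piecematch}]
The two sides of $S$ have equal size. Suppose there is no perfect matching. By Hall's theorem, some set $A$ within one side has a $\Gamma$-neighborhood $B$ with $|B|<|A|\le|S|/4+1/2$. (Take a minimal violator or the complement of its neighborhood in the other side, whichever is smaller.)

We have $\gamma(A,B^c)=0$. So \eqref{eq:deg} gives $\partial=\gamma(B,S)-\gamma(A,S)=O(\delta|A|)$. Also $\tau\le2\beta|A|$. The sets $\tA$ and $\tB$ of Lemma~\ref{lem:model} lie on the sides of $A$ and $B$, respectively. Hence $\partial_h(\tA,\tB)$ is the weight of the cut around $\tA\cup\tB$, and by (ii) it is $O(\delta|A|)$.

By (i) and \eqref{eq:short}, $\pi(\tA)=(1\pm O(\delta))|A|$ and $\pi(\tB)\le(1+O(\delta))|A|$. Moreover $\pi(V(X))\ge sp\ge\ell^{16}$, so Lemma~\ref{lem:typical}(a) gives $|S|=(1\pm O(\delta))\pi(V(X))$. Thus $|A|\le0.3\,\pi(V(X))$, and both sides of the cut have $\pi$-weight at least $|A|/2$. The conductance of $X$ forces the cut to have weight at least $\ell^{-3}|A|/2$. This contradicts $\delta=\ell^{-4}$.
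\end{proof}

\subsection{The Final Matching}

We now work in the final host, where every edge of $G$ has $h_{uv}\ge p/D$. We keep the notation of Lemma~\ref{lem:model}. The first claim shows that the set $W$ makes the error $\tau$ negligible.

\begin{claim}\label{cl:W}
W.h.p., all $A\subseteq S\setminus W$ and $B\subseteq S$ satisfy $\Lambda\tau=O(\partial)$.
\end{claim}
\begin{proof}
Write $\partial_k=\partial_k(A,B)$. Let $k^0_{uv}=p/(D\pi_u\pi_v)\le k_{uv}$ on the edges of $G$, and zero elsewhere. Apply Lemma~\ref{lem:typical}(a) with $a_u=p/\pi_u$ on the neighbors of $v$, so that $\pi(a)=s$. It gives $k^0(v,S)=(1\pm O(\delta))\kappa_v/\beta$ for all $v\in S$. Since $k^0(B,S)\le k^0(A,S)+\partial_k$, we get
\[
\kappa(B)\le2\kappa(A)+2\beta\partial_k .
\]
Next, $k_{uv}\le\kappa_v$. So by the Chernoff bound, w.h.p.\ every $v\in S$ satisfies $k(v,W)\ge\frac12\sum_{u\in S}\Lambda\kappa_uk_{uv}-\ell\kappa_v$. Sum this over $v\in B$, and use $W\cap A=\emptyset$, $\Lambda\kappa_u\le1$ and \eqref{eq:deg}:
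\[
\partial_k\ge k(B,W)\ge\frac12\sum_{u\in A}\Lambda\kappa_u\,k(u,B)-\ell\kappa(B)\ge\frac\Lambda4\kappa(A)-\partial_k-\ell\kappa(B).
\]
The two displays give $\Lambda\tau=O(\partial_k)$. Now use $\partial_k\le2\partial+\tau$.
\end{proof}

The second claim uses the fact that $S$ is the set left uncovered by a matching. Define the \emph{imbalance} of a pair by
\[
\operatorname{im}(A,B)=\big(|A\cap S|-\pi(A)\big)-\big(|B\cap S|-\pi(B)\big).
\]

\begin{claim}\label{cl:balance}
W.h.p., all $A,B\subseteq S$ satisfy $|\operatorname{im}(\tA,\tB)|=O(\partial/\ell+\ell^8\tau)$.
\end{claim}
\begin{proof}
Let $H=\partial_h(\tA,\tB)$ and $m=|\tA|+|\tB|$. Apply \eqref{eq:short} to the vectors equal to $p/\pi_v$ on $\tA$ and on $\tB$. Together with \eqref{eq:kappa}, this gives $m/s=O(\tau+\beta\partial)$.

We first replace $(\tA,\tB)$ by a pair with a much shorter description. Measure the distance between two pairs by the total size of their two symmetric differences. With weights $1/D$ on $G$, the cut value of $(\tA,\tB)$ is at most $H/p$. The second case of Claim~\ref{cl:finger} therefore gives a pair $(A_1,B_1)$ of length $j'=O(\ell m/D)$ within distance $O(H/p)$ of $(\tA,\tB)$. Let $(A_2,B_2)$ minimize
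\[
\partial_h(A_2,B_2)+p\cdot\operatorname{dist}\big((A_2,B_2),(A_1,B_1)\big),
\]
with ties broken by a fixed rule. This pair also has length $j'$. Comparison with the candidate $(\tA,\tB)$ shows that $\partial_h(A_2,B_2)=O(H)$, and that the sets $U=\tA\triangle A_2$ and $U'=\tB\triangle B_2$ have total size $O(H/p)$.

Cut weight is subadditive under symmetric difference, so $\partial_h(U,U')=O(H)$. By Claim~\ref{cl:own},
\[
\pi(U)+\pi(U')=\partial_h(U,U')+2h(U,U')\le O(H)+O(\ell^2p)(|U|+|U'|)=O(\ell^2H).
\]
Applying \eqref{eq:short} to the four set differences gives
\[
|\operatorname{im}(\tA,\tB)-\operatorname{im}(A_2,B_2)|=O\big(\delta\ell^2H+\ell^7(j+j')\big).
\]

Now let $f=\mathbf 1_{A_2}-\mathbf 1_{B_2}$. Since $\mathbf 1[v\in S]-\pi_v=-\sum_{e\ni v}(M_e-w_e)$,
\[
\operatorname{im}(A_2,B_2)=-\sum_{e=(X,u,v)}(f_u+f_v)(M_e-w_e).
\]
The virtual graph $\omega^X$ has the same degrees as $X$. By the conductance bound, each of its cuts weighs at most $\ell^3$ times the same cut in $X$. Negate $f$ on $R_X$ and sum over level sets to get
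\[
\sum_{uv}\omega^X_{uv}|f_u+f_v|\le\ell^3\sum_{uv\in E(X)}|f_u+f_v| .
\]
Multiply by $p_X/D$ and sum over $X$. This gives $\sum_ep_ew_e|f_u+f_v|\le\ell^3\partial_h(A_2,B_2)$. Apply Lemma~\ref{lem:edges} with $\theta=\delta p$ and $z=\ell j'$, with a union bound over all pairs of length $j'\ge1$. (If $j'=0$, then $f=0$.) We obtain
\[
|\operatorname{im}(A_2,B_2)|=O(\delta\ell^3H+\ell^7j'/p)=O(H/\ell+\ell^8m/s).
\]
Substituting the bounds on $H$, $j$, $j'$ and $m/s$ proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:final}]
We first show that all $A\subseteq S\setminus W$ and $B\subseteq S$ satisfy
\begin{equation}\label{eq:key}
\big|\,|A|-|B|-\gamma(A,S)+\gamma(B,S)\,\big|\le\partial_\gamma(A,B)/10 .
\end{equation}
The expression inside the absolute value is $\sum_{v\in S}(\mathbf 1_A(v)-\mathbf 1_B(v))(1-\gamma(v,S))$. By \eqref{eq:deg} and Lemma~\ref{lem:model}(i), passing to $(\tA,\tB)$ changes this sum by $O(\delta(\partial+\tau))$. By Lemma~\ref{lem:model}(iii) and Claim~\ref{cl:balance}, the new sum is $O(\partial/\ell+\ell^8\tau)$ in absolute value. By Claim~\ref{cl:W}, the total is $O(\partial/\ell)$, which proves \eqref{eq:key}.

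Next, every $K\subseteq S\setminus W$ with $|K|\ge3$ has $\gamma(K,K^c)\ge2$. Suppose not. Then $\partial_\gamma(K,K)<4$, so $\kappa(K)\le1/4$ by Claim~\ref{cl:W}, and $\partial_k(K,K)\le9$ by Lemma~\ref{lem:model}(i). Each $v\in K$ has $k(v,K)\le\kappa(K)$, and so $k(v,K^c)\ge1/2$. Hence $|K|\le9$. But then $\gamma(K,K^c)\ge3(1-O(\delta)-8/\Lambda)>2$, a contradiction.

Suppose now that no matching covers $S\setminus W$. Add a clique of more than $|S|$ new vertices, joined to all of $W$, so that the number of vertices is even. The new graph has no perfect matching. By Tutte's theorem and parity, deleting some set $T'$ leaves at least $|T'|+2$ odd components. The set $T'$ cannot contain the whole clique, so only one component meets the clique or $W$. Thus, for $T=T'\cap S$, more than $|T|$ odd components of $\Gamma-T$ avoid $W$.

Let $I$ be the set of singletons among these components, and let $r$ be the number of the others. Then $\gamma(I,T^c)=0$, and
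\[
\gamma(T,S)-\gamma(I,S)=\partial_\gamma(I,T)=\gamma(T,I^c)\ge2r .
\]
By \eqref{eq:key}, $|T|\ge|I|+0.9\,\partial_\gamma(I,T)\ge|I|+r$, a contradiction.
\end{proof}

This completes the proof of Lemma~\ref{lem:stage}, and with it Theorem~\ref{thm:main}.

\section{Random Arrivals: The Whole Range of $q$}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Let $g=\lfloor q^2/(\ell^2\Delta)\rfloor$. If $g=0$, apply Theorem~\ref{thm:main} with $\min\{q,\lfloor\sqrt\Delta\rfloor\}$. Otherwise let
\[
T=\min\big\{\Delta,\ \lceil\Delta/g+\sqrt{\ell\Delta/g}\,\rceil\big\}.
\]
Cut the stream greedily into maximal segments of maximum degree at most $T$. Color each segment by Theorem~\ref{thm:main} with $T+\lfloor\sqrt T\rfloor$ new colors, reusing the memory. The space is $\Ot(n\sqrt T)=\Ot(n\Delta/q)$.

For the analysis, divide the stream into $g$ intervals whose lengths differ by at most one. A vertex has expected degree at most $\Delta/g+1$ in each, and $\Delta/g\ge\ell^2$. By the Chernoff bound for sampling without replacement, w.h.p.\ every interval has maximum degree at most $T$. The greedy rule then creates at most $g$ segments. The number of colors is at most $g(T+\sqrt T)=\Delta+O(\sqrt{\ell g\Delta})\le\Delta+q$.
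\end{proof}

\appendix
\section{Appendix: A Space Lower Bound}\label{app:lb}

\begin{proposition}
There is a constant $\varepsilon>0$ with the following property. Let $\Delta$ be even, $n\ge5\Delta$ and $1\le q\le\varepsilon\sqrt\Delta$. Any one-pass algorithm that outputs all edges with a proper $(\Delta+q)$-coloring, with failure probability at most $\varepsilon$, uses $\Omega(n\Delta/q)$ bits.
\end{proposition}
\begin{proof}
The first part of the stream has $\lfloor n/(5\Delta)\rfloor$ disjoint bipartite blocks. A block has sides $A$ and $B$ of sizes $2\Delta$ and $\Delta$, each divided into pairs. Between each pair of $A$ and each pair of $B$, place one of the two perfect matchings at random. The degrees are $\Delta/2$ in $A$ and $\Delta$ in $B$.

Let $r=Kq^2\le\Delta$, where $K$ is a large even constant. For the second part, choose a random block and random distinct \emph{terminals} $u_1,v_1,\dots,u_r,v_r$ in its side $A$. Take new sets $U$ and $U'$ of size $\Delta$. Join each $u_i$ to half of $U$ and each $v_i$ to half of $U'$, so that every new vertex gets $r/2$ edges. Add a $(\Delta-r/2)$-regular bipartite graph between $U$ and $U'$.

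Fix the coins of an algorithm with $\sigma\le\varepsilon n\Delta/q$ bits so that it fails on this distribution with probability at most $\varepsilon$. Call a first-part edge \emph{pending} if it has not been reported when that part ends. In a correct run, the memory state and the second part determine the pending edges. A fixed set of $t$ edges occurs in the first part with probability at most $2^{-t/2}$. So, except with probability $2\varepsilon$, the run is correct and at most $2\sigma+2\log_2(1/\varepsilon)=O(\varepsilon n\Delta/q)$ edges are pending. The second part is independent of the pending edges. By Markov's inequality, except with probability $O(K\varepsilon)$, at most $\Delta^2/10$ of them lie in the chosen block and at most $q\Delta$ touch a terminal.

Let $\chi_c(v)$ indicate that color $c$ was reported at $v$ during the first part, and let $I_c=\sum_i(\chi_c(u_i)-\chi_c(v_i))$. The second-part edges of color $c$ cover equally many vertices of $\{u_i\}\cup U'$ and $\{v_i\}\cup U$, and these sets have equal size. Each of their at most $4\Delta$ vertices has degree $\Delta$ and so misses exactly $q$ colors. Hence $\sum_c|I_c|\le4q\Delta+q\Delta$, except with probability $O(K\varepsilon)$.

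On the other hand, condition on the first part and the block, and suppose at least $0.9\Delta^2$ edges of the block have been reported with a proper coloring. Each color appears at no more than $\Delta$ vertices of $A$. So at least $\Delta/3$ colors appear at between $\Delta/2$ and $\Delta$ of them. For such a color, each term of $I_c$ is nonzero with probability at least $3/8$. Given the unordered pairs $\{u_i,v_i\}$, the signs of the terms are independent and uniform. Thus $\E|I_c|=\Omega(\sqrt r)$ for these colors, and $\E I_c^2\le r$ for all colors.

By the Paley--Zygmund inequality, $\sum_c|I_c|\ge\alpha\Delta\sqrt r$ with probability at least $\alpha$, for an absolute constant $\alpha>0$. Choosing $K>(5/\alpha)^2$ and then $\varepsilon$ small enough gives a contradiction.
\end{proof}

\end{document}
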